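# Every liberation of $O_N$ or $U_N$ is easy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the half-liberation $O_N^*$ is the only compact quantum group strictly between $O_N$ and $O_N^+$, solving a problem of Banica, Bichon, Collins and Curran. We also prove that $PU_N$ is maximal in the quantum automorphism group of $M_N(\mathbb C)$, and that every compact quantum group between $U_N$ and $U_N^+$ appears in the list of Mang and Weber. The main step is a rigidity theorem for planar algebras. It also shows that every 3-supertransitive subfactor planar algebra is Temperley–Lieb or has property (T).

## 1. Introduction

A compact matrix quantum group is *easy* if its intertwiner spaces are spanned by the maps $T_p$ attached to partitions [BS]. Categories of partitions can be classified combinatorially, and the work of Mang and Weber on non-hyperoctahedral categories [MW3] belongs to this programme. Such a classification does not see relations given by *linear combinations* of partitions. A basic question is whether it misses any quantum group between a classical group and its free version.

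The best previous results are the following.

- Banica and Vergnioux [BV] showed that $O_N^*$, defined by $abc=cba$, is the only **easy** quantum group strictly between $O_N$ and $O_N^+$.
- Banica, Bichon, Collins and Curran [BBCC] showed that nothing lies strictly between $O_N$ and $O_N^*$. They left open whether $O_N^*$ is the only intermediate quantum group in $O_N\subset O_N^+$ for $N\ge3$. The case $N=2$ follows from work of Podleś. The expected answer is stated as a conjecture in [BB].
- Mang and Weber [MW1, MW2] classified the **easy** quantum groups between $U_N$ and $U_N^+$.

We remove the easiness assumption. Write $PU_N^+$ for the quantum automorphism group of $(M_N(\mathbb C),\mathrm{tr})$.

**Theorem A.** *Let $N\ge3$. If $O_N\subset G\subset O_N^+$, then $G$ is $O_N$, $O_N^*$ or $O_N^+$.*

**Theorem B.** *Let $N\ge3$. If $PO_N\subset H\subset PU_N^+$, then $H$ is $PO_N$, $PU_N$ or $PU_N^+$.*

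**Theorem C.** *Let $N\ge2$. Every compact quantum group $U_N\subset G\subset U_N^+$ is easy. It is therefore given by one of the Mang–Weber categories $\mathcal S_m$ ($m\ge1$) or $\mathcal I_D$ ($D$ a subsemigroup of $\mathbb N_0$).*

**Theorem D.** *A spherical subfactor planar algebra $\mathcal P$ with $\mathcal P_3=TL_3$ is either the Temperley–Lieb planar algebra $TL$ or has property (T).*

We also obtain a free analogue of Larsen's alternative for compact Lie groups [K].

**Theorem E.** *Let $G\subset O_N^+$ have fundamental representation $u$, and suppose $\dim\mathrm{Fix}(u^{\otimes6})=5$. Then either $G=O_N^+$ or the classical group $G\cap O_N$ is finite.*

The example $O_N^*$ shows that $\mathcal P_2=TL_2$ would not suffice in Theorems D and E.

There are consequences for the bistochastic and symmetric cases as well. Since $B_N^+\cong O_{N-1}^+$ [R], exactly one quantum group lies strictly between $B_N$ and $B_N^+$ for $N\ge4$. We do not settle the maximality of $S_N\subset S_N^+$ (see [Mc]), but by Theorem D the representation category of any counterexample has property (T).

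**Method.** As in Jones's work on quadratic tangles [J2], we study multiplication and rotation on the first box space that is larger than Temperley–Lieb. The new ingredient is the conservation law of a continuous symmetry. It forces a new box to carry charge from each leg to the opposite side, and this contradicts positivity once the box has eight or more legs. The mechanism is analogous to the Eastin–Knill obstruction for quantum codes [EK].

## 2. Currents

Let $\mathcal P$ be a shaded spherical subfactor planar algebra [J1] with loop value $\delta\ge2$. The space $\mathcal P_k$ consists of boxes with $2k$ legs. We suppress the shading; all statements apply to both shadings.

Write $\mathrm{Tr}$ for the closure of a rectangular diagram, $E_i$ for the unnormalised cup-cap diagrams, and $f_k$ for the Jones–Wenzl projections. Put $d_k=\mathrm{Tr}f_k=d_k(\delta)$, where $d_0(t)=1$, $d_1(t)=t$ and $d_{k+1}(t)=td_k(t)-d_{k-1}(t)$.

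A *dot* is a point on a string together with a transverse direction.

**Definition.** A *current* on $\mathcal P$ assigns a complex number to every closed $\mathcal P$-labelled diagram on the sphere with two unordered dots, subject to four rules.

- **(C1)** The value is isotopy invariant and multilinear in the labels. A dot-free disc may be replaced by its value in $\mathcal P$. Reversing a dot changes the sign.
- **(C2)** Placing a clockwise dot on each leg of a box in turn, and summing, gives zero.
- **(C3)** $\mathrm{Tr}(D^*D)\ge0$ for every linear combination $D$ of rectangular diagrams with one dot.
- **(C4)** A diagram vanishes if it contains a circle that has one dot and bounds an empty disc. A single circle with two equally directed dots has value $\delta$.

**Theorem 2.1.** *If $\mathcal P$ has a current and $\mathcal P_3=TL_3$, then $\mathcal P=TL$.*

We prove this in Section 3. Currents arise in two ways.

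### 2.1. From a one-parameter group

Let $V=\mathbb C^N$. For $H\subset PU_N^+$, the spaces $\mathrm{Fix}_H((V\otimes\bar V)^{\otimes k})$ form a planar subalgebra of the tensor planar algebra, with $\delta=N$. It determines $H$, and it equals $TL$ exactly when $H=PU_N^+$ [B1, B2].

Suppose $H\cap PU_N$ is infinite. Then it contains $\mathrm{Ad}\,e^{itX}$, $t\in\mathbb R$, for some Hermitian $X$ with $\mathrm{Tr}X=0$ and $\mathrm{Tr}X^2=N$. Let a dot insert $X$ into the tensor network if it points to the shaded side, and $-X$ otherwise. Rule (C2) expresses invariance under $e^{itX}$, and the other rules are immediate. So this is a current.

*Proof of Theorem E.* If $G\cap O_N$ is infinite, apply Theorem 2.1 to the projective version $PG$. It gives $\mathrm{End}(u^{\otimes k})=TL_k$ for all $k$. The range of each $f_k$, $k\ge1$, is then irreducible of dimension greater than one, so it has no fixed vector. Hence $G=O_N^+$. ∎

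### 2.2. From the failure of property (T)

This subsection is used only for Theorem D.

**Proposition 2.2.** *If $\mathcal P$ does not have property (T), then it has a current.*

*Proof.* Let $\mathcal C$ be the unshaded even part of $\mathcal P$, and $C_u(\mathcal C)$ the Popa–Vaes completion of its fusion algebra. In it, $\|\alpha\|\le d(\alpha)$ for each simple object $\alpha$. We use two known facts.

- Property (T) is equivalent to the existence of a nonzero projection $p\in C_u(\mathcal C)$ with $\alpha p=d(\alpha)p$ for all $\alpha$ [PV, Proposition 5.5].
- The fusion algebra is the weight-zero corner of the annular algebra, and the representations of $C_u(\mathcal C)$ are the restrictions of annular representations [GJ]. Thus every state $\omega$ satisfies $\omega(S^*S)\ge0$ for linear combinations $S$ of diagrams in a disc with one unshaded puncture.

Let $\chi$ be the class of the two-string object. Every simple $\alpha$ occurs in some $\chi^k$, so every state $\omega$ satisfies
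$$0\le d(\alpha)-\mathrm{Re}\,\omega(\alpha)\le\delta^{2k}-\omega(\chi^k).\tag{1}$$
If $\delta^2$ were isolated in the spectrum of $\chi$, then by (1) its spectral projection would satisfy $\alpha p=d(\alpha)p$. So there is a sequence of numbers $0<t<\delta$ tending to $\delta$, and there are states $\omega_t$, with
$$\omega_t(\chi a)=\omega_t(a\chi)=t^2\omega_t(a)\quad\text{for all }a.$$

We evaluate closed diagrams with two punctures as follows. If both punctures are unshaded, each of their two orderings gives an element of the fusion algebra, and we average $\omega_t$ over the two. This sends $\alpha$ to $\mathrm{Re}\,\omega_t(\alpha)$. A shaded puncture is defined as $t^{-1}$ times an unshaded puncture inside a small circle.

This evaluation is nonnegative on $\mathrm{Tr}(S^*S)$, because both orderings are. A small circle around either kind of puncture contributes a factor $t$. By (1), the value of a fixed diagram differs from its unpunctured value by $O(\delta-t)$.

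Now interpret a dot as a puncture just ahead of it minus a puncture just behind it. Multiply the resulting sum of four terms by $\delta/(2(\delta-t))$. The unpunctured values cancel, so the result is bounded as $t\to\delta$. Take its limit along a fixed free ultrafilter.

Rules (C1) and (C3) pass to the limit, and (C2) is a telescoping sum. An empty circle with one dot produces a factor $\pm(\delta-t)$, and the other dot produces a difference of order $\delta-t$, so the limit is zero. A circle with two equally directed dots has value $(2\delta-2t)\,\delta/(2(\delta-t))=\delta$. This proves (C4). ∎

Theorem D follows from Theorem 2.1 and Proposition 2.2 when $\delta\ge2$. When $\delta<2$ the depth is finite, so property (T) is automatic.

## 3. Proof of Theorem 2.1

Suppose $\mathcal P\ne TL$, and let $n\ge4$ be minimal with $\mathcal P_n\ne TL_n$. Put
$$\eta=\frac1{\delta^2-1}\in(0,\tfrac13],\qquad h=\sqrt\eta,\qquad f=f_n,\qquad \mathrm{tr}=d_n^{-1}\mathrm{Tr}.$$
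Give $\mathcal P_n$ the inner product $\langle a,b\rangle=\mathrm{tr}(a^*b)$ and the associated norm. The one-click rotation $\rho$ is unitary.

Let $L$ be the orthogonal complement of $TL_n$. Capping two adjacent legs of an element of $L$ gives an element of $\mathcal P_{n-1}=TL_{n-1}$ orthogonal to $TL_{n-1}$, hence zero. So Jones–Wenzl projections on consecutive legs act as the identity on $L$. Moreover, $L$ is stable under $\rho$ and $*$, and $f\mathcal P_nf=\mathbb Cf\oplus L$.

### 3.1. Removing dots

Let $X_i$ be the identity diagram with a right-pointing dot on string $i$. Put $J_k=X_1+\dots+X_k$ and $J_0=0$. Define $\Psi_k\in\mathcal P_k$ by
$$\mathrm{Tr}(\Psi_ka)=\mathrm{Tr}(J_k^2a)\qquad(a\in\mathcal P_k).$$
It is central by (C2) and positive by (C3). We may replace $J_k^2$ by $\Psi_k$ in any closed diagram, because the rest of that diagram is a dot-free disc.

Suppose the annular closure of a Temperley–Lieb diagram $T$ has $r$ essential and $c$ inessential circles. Counted with signs, $J_k$ puts one dot on each essential circle and none on the others. So (C4) gives
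$$\mathrm{Tr}(J_k^2T)=r\delta^{r+c}=\delta\,\partial_t(t^r\delta^c)|_{t=\delta}.$$
The annular closure of $f_k$ is $d_k(t)$ when essential circles have weight $t$. Therefore
$$\mathrm{Tr}(\Psi_kf_k)=d_k\psi_k,\qquad\text{where}\quad\psi_k=\delta\,d_k'(\delta)/d_k(\delta).$$
It follows that
$$\Psi_kf_k=\psi_kf_k\quad(k<n),\qquad \Psi_nf=\psi_nf+\zeta,\tag{2}$$
where $\zeta\in L$ is self-adjoint and central. In particular $\Psi_1=1$ and $\Psi_2=2\delta^2\eta f_2$. Thus dots on two adjacent strings may be replaced according to
$$X_1X_2=\eta(1-\delta E_1).\tag{3}$$

**Lemma 3.1.** $\|\zeta\|\le2h$.

*Proof.* Let $x\in L$. The diagram $\mathrm{Tr}(xX_iX_j)$ contains an undotted cap on $x$ unless $\{i,j\}=\{1,n\}$. Hence
$$\mathrm{Tr}(\zeta x)=2\mathrm{Tr}(xX_1X_n)=2\mathrm{Tr}(TS),$$
where $T$ is $xX_n$ with its last string closed, and $S=f_{n-1}X_1f_{n-1}$.

In each of $\mathrm{Tr}(T^*T)$ and $\mathrm{Tr}(S^*S)$, the two dots lie on adjacent strings and point in opposite directions. Replacing them by $\eta(\delta E-1)$, as in (3), gives
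$$\mathrm{Tr}(T^*T)=\eta\delta d_n\|x\|^2,\qquad 
\mathrm{Tr}(S^*S)=\eta\Big(\frac{\delta d_{n-1}^2}{d_{n-2}}-d_{n-1}\Big)=\frac{\eta\,d_{n-1}d_n}{d_{n-2}}.$$
The ratios $d_{k+1}/d_k$ decrease, so $\delta d_{n-1}/d_{n-2}\le d_2=1/\eta$. Cauchy–Schwarz, which holds by (C3), yields $|\mathrm{tr}(\zeta x)|^2\le4\eta\|x\|^2$. ∎

### 3.2. The main inequality

Let $\gamma\ge0$ be the maximum of $\mathrm{tr}(x^3)$ over self-adjoint unit vectors $x\in L$ of either shading. Fix a maximiser $x$. Lagrange multipliers give $x^2=f+\gamma x$. Write $\gamma=\beta^{-1}-\beta$ with $0<\beta\le1$. The eigenvalues of $x$ in $f\mathcal P_nf$ are $\beta^{-1}$ and $-\beta$, so $x+\beta f\ge0$.

By a theorem of Banach [Ba], the norm of a symmetric trilinear form on a real Hilbert space equals its supremum on the diagonal of the unit sphere. Apply this to $\mathrm{Re}\,\mathrm{tr}(abc)$. Since $\zeta$ is central, splitting $a$ into real and imaginary parts gives
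$$|\langle a,\zeta a\rangle|\le\gamma\|\zeta\|\,\|a\|^2\qquad(a\in L).\tag{4}$$

Define $\theta_l\ge0$ by $f(\rho^lf)f=\pm\theta_lf$. It is the absolute value of the coefficient in $f_n$ of the identity diagram rotated by $l$ clicks, and $\theta_l=\theta_{n-l}$. In the standard expansion [Mo]
$$f_n=\sum_{i=1}^n(-1)^{n-i}\frac{d_{i-1}}{d_{n-1}}\,f_{n-1}E_{n-1}E_{n-2}\cdots E_i,$$
only the term $i=l$ contributes to the rotated identity whose innermost lower cap is at position $l$. Removing that cap leaves the identity on $n-1$ strings rotated by $l-1$ clicks. Consequently
$$\theta_0=1,\qquad\theta_1=\frac1{d_{n-1}},\qquad\theta_2=\frac{\delta}{d_{n-1}d_{n-2}}.$$

**Lemma 3.2.** *Let $\phi=\sum_{i=1}^n\phi_iX_i$ with real coefficients. Put $c_k=\phi_k-\phi_{k+1}$ for $0\le k\le n$, where $\phi_0=\phi_{n+1}=0$. Then*
$$\beta^2F+R+W\ge0,\tag{5}$$
*where*
$$F=-\tfrac12\sum_{k,l}c_kc_l\,\psi_{|k-l|},\qquad R=-\tfrac12\sum_{k,l}c_kc_l\,\psi_{\min(k+l,\,2n-k-l)},$$
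$$W=h\sum_l|c_lc_{n-l}|\,(\gamma+2\beta\theta_l).$$

*Proof.* We have $\phi=\sum c_kJ_k$ and $\sum c_k=0$. For $a,b\ge0$, rule (C3) applied to $b^{1/2}\phi a^{1/2}$ gives $\mathrm{tr}(a\phi b\phi)\ge0$. Taking $a=b=x+\beta f$, we obtain
$$0\le\beta^2\,\mathrm{tr}(f\phi f\phi)+\langle x+2\beta f,\phi x\phi\rangle.$$
Taking $a=f$ and $b=1-f$ gives $\mathrm{tr}(f\phi f\phi)\le\mathrm{tr}(f\phi^2)$. The latter equals $F$, because $\phi^2=-\frac12\sum c_kc_l(J_k-J_l)^2$ and partial traces of $f$ are multiples of Jones–Wenzl projections.

Next,
$$\phi x\phi=-\tfrac12\sum_{k,l}c_kc_l\,\big(J_k^2x-2J_kxJ_l+xJ_l^2\big).$$
The bracket is the square of the sum of clockwise dots on $k+l$ consecutive legs of $x$. By (C2) we may use the other $2n-k-l$ legs instead. By (2), the bracket can therefore be replaced by $\psi_{\min(k+l,\,2n-k-l)}\,x$, plus the extra term $\rho^{-l}(\zeta\,\rho^lx)$ when $k+l=n$.

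The main terms contribute $R$. For the extra terms, (4), the definition of $\theta_l$ and Lemma 3.1 give
$$|\langle\rho^l(x+2\beta f),\zeta\,\rho^lx\rangle|\le2h(\gamma+2\beta\theta_l).$$
So they contribute at most $W$. ∎

### 3.3. The inequality has no solution

Writing $\delta=2\cosh s$, we have
$$\psi_k=\coth s\,\big((k+1)\coth((k+1)s)-\coth s\big),$$
interpreted as a limit when $s=0$. Since $z\coth z$ is convex, so is the sequence $\psi_k$. Put $g_0=1$ and $g_r=\frac12(\psi_{r+1}-2\psi_r+\psi_{r-1})\ge0$. Then $F=\sum\phi_i\phi_jg_{|i-j|}$.

Let $\varepsilon=\eta^2/(1-\eta)$, so that $\eta^2\le\varepsilon\le\frac32\eta^2$. Direct computation gives
$$\psi_0=0,\quad\psi_1=1,\quad\psi_2=2+2\eta,\quad\psi_3=3+4\eta+4\varepsilon,$$
$$\psi_4=4+\frac{6\eta+2\eta^2}{1-\eta-\eta^2}\ge4+6\eta+8\eta^2+14\eta^3.$$
Since $n\ge4$, we also have $h\theta_1\le\varepsilon$ and $\theta_2\le\varepsilon$.

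Put $y=\beta/h$. Then
$$\beta^2=\eta y^2\le1,\qquad h\beta=\eta y,\qquad h\gamma=1/y-\eta y.$$
We apply (5) to several choices of $\phi$.

**Step 1.** For $\phi=X_1$ we have $F=1$, $R=-\eta$ and $W=0$. Hence $y\ge1$.

**Step 2.** For $\phi=X_2-X_{n-1}$, convexity gives
$$R=-2g_3-2(\psi_n-\psi_{n-1})\le-2-4\eta-8\varepsilon.$$
If $n\ge5$, then $F\le2$ and
$$W=4h\gamma+4h\beta(\theta_1+\theta_2)\le4h\gamma+8\varepsilon.$$
If $n=4$, then $F=2-2\eta$ and
$$W=6h\gamma+4h\beta(\theta_1+2\theta_2)\le6h\gamma+9\varepsilon\le6h\gamma+8\varepsilon+2\eta\beta^2.$$
Set $\kappa=2$ in the first case and $\kappa=3$ in the second. In both cases (5) gives $(1-\beta^2)(\kappa/y-1)\ge2\eta$. Hence
$$y<\kappa,\qquad \eta y\le\frac{\kappa-y}{2+\kappa y-y^2}.\tag{6}$$

**Step 3: the case $n\ge5$.** For any $n\ge4$ and $t>0$, the choice $\phi=X_1-t(X_{n-1}+X_n)$ gives
$$\begin{aligned}
F&\le1+t^2\psi_2,\\
R&=-\eta-t(\psi_n-\psi_{n-2})-t^2(\tfrac12\psi_4-\psi_2),\\
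W&=2t(1/y+\eta y)+\mathbf 1_{n=4}\;t^2(1/y-\eta y+2\eta y\theta_2).
\end{aligned}\tag{7}$$
Also $\psi_n-\psi_{n-2}\ge2+4\eta+8\eta^2$.

Let $n\ge5$ and take $t=1$. Then (5) gives
$$\eta y^2(3+2\eta)+2/y+2\eta y\ge2+6\eta+8\eta^2.$$
Since $y<2$, this implies $\eta y(3y^2+2y-6)\ge2(y-1)\ge0$. Combining with (6), we get
$$(2-y)(3y^2+2y-6)\ge2(y-1)(2+2y-y^2).$$
For $z=y-1\ge0$ this reads $z^3+5z^2-3z+1\le0$. That is false, because $5z^2-3z+1>0$.

**Step 4: the case $n=4$.** For $\phi=X_1+X_2-X_3-X_4$ we have
$$F=4\psi_2-\psi_4\le4+2\eta,\qquad R=4\psi_2-3\psi_4\le-4-10\eta-24\eta^2-42\eta^3,$$
and $W=6/y-2\eta y+8\eta y\theta_2$. Since $y<3$, we have $2\eta^2y^2\le18\eta^2$ and $8\eta y\theta_2\le36\eta^3$. So (5) gives
$$\eta y(2y^2-y-5)\ge2y-3.$$
If $y\ge\frac32$, this and (6) imply
$$(3-y)(2y^2-y-5)\ge(2y-3)(2+3y-y^2).$$
This says $2y^2-7y+9\le0$, which is false. Thus $1\le y<\frac32$.

Return to (7). In this range of $y$, the coefficient of $t^2$ in the resulting bound for $\beta^2F+R+W$ is at most
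$$1/y+\eta(2y^2-y-1)+\eta^2(2y^2-4)+\eta^3(3y-7)\le1/y+3\eta.$$
Take $t=2\eta$ and divide (5) by $\eta$. With $z=(y-1)^2/y\in[0,\frac16]$ we obtain
$$0\le\frac{y-1}{y}(y^2+y-4)+4\eta z-4\eta^2.$$
Now $y^2+y-4\le-\frac14\le-\frac12(y-1)$. So the right side is at most
$$-\tfrac12z+4\eta z-4\eta^2=-(2\eta-z)^2-z(\tfrac12-z)<0.$$
This contradiction proves Theorem 2.1. ∎

## 4. Proof of Theorems A and B

Let $PO_N\subset H\subset PU_N^+$ with $N\ge3$, and let $\mathcal P_k\subset\mathrm{End}_{O_N}(V^{\otimes k})$ be its planar algebra.

If $\mathcal P_3=TL_3$, then $H=PU_N^+$ by Section 2.1 and Theorem 2.1. If $\mathcal P_2\ne TL_2$, then $\mathcal P_2$ is the whole three-dimensional Brauer algebra. In that case $\mathcal P$ contains the crossing, hence all pairings, and $H=PO_N$.

It remains to treat the case $\mathcal P_2=TL_2$, $\mathcal P_3\ne TL_3$. We show that $\mathcal P_3$ contains the half-crossing $w$, which exchanges the first and third tensor factors.

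Under $O_N$, the range of $f_3$ decomposes as
$$[3]\oplus[1^3]\oplus[1]\oplus(\mathbb C^2\otimes[2,1]).$$
The four irreducibles are inequivalent. Their dimensions are $N(N-1)(N+4)/6$, $\binom N3$, $N$ and $N(N^2-4)/3$. The summands other than $[1]$ make up the traceless tensors. There $S_3$ acts by the trivial, sign and two-dimensional representations.

A projection $P$ in $A=f_3\mathcal P_3f_3$ is therefore given by numbers $\epsilon_1,\epsilon_2,\epsilon_3\in\{0,1\}$ on the first three summands and a projection $P'\in M_2(\mathbb C)$. Let $s_1,s_2$ be the adjacent transpositions. The left and right partial traces of $P$ are multiples of $f_2$, so
$$\mathrm{Tr}(Ps_i)=\mathrm{Tr}(P)/(N+1).$$
The case $P=f_3$ shows that $s_i$ compresses to $-1/(N+1)$ on $[1]$. For general $P$, the equation then says that $\tau=\mathrm{Tr}(P's_i)$ is independent of $i$ and that
$$\epsilon_1N(N-1)(N+4)-\epsilon_2(N-1)(N^2-4)-12\epsilon_3+2(N^2-4)\big((N+1)\tau-\mathrm{rk}\,P'\big)=0.\tag{8}$$

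If $P'=0$, then (8) forces $P=0$, since for $\epsilon_1=1$ its left side is at least $4(N^2-4)$. So $A$ embeds in $M_2(\mathbb C)$. It also has a character and is not $\mathbb C$. Hence $A\cong\mathbb C^2$.

Let $P$ be the minimal projection with $\epsilon_1=0$. Then $\mathrm{rk}\,P'=1$ and
$$(N+1)\tau=1+\epsilon_2\frac{N-1}2+\frac{6\epsilon_3}{N^2-4}.\tag{9}$$
Choose Pauli matrices on $\mathbb C^2$ so that $s_1,s_2=\frac12\sigma_z\pm\frac{\sqrt3}2\sigma_x$ and $w=-\sigma_z$. Then
$$P'=\tfrac12(1+2\tau\sigma_z+\nu\sigma_y),\qquad4\tau^2+\nu^2=1.$$
In particular $0<\tau\le\frac12$.

The element $P-\mathrm{tr}(P)f_3$ spans the orthogonal complement of $TL_3$. It is thus an eigenvector of the two-click rotation, which has order three. The fifteen Brauer diagrams are linearly independent because $N\ge3$. The rotation cyclically permutes the two 3-cycles and the self-adjoint cup-cap $E_{13}$ on factors 1 and 3. Therefore the coefficient $a$ of a 3-cycle in $P$ satisfies $a^3\in\mathbb R$.

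On traceless tensors only the permutation diagrams act nontrivially. Fourier inversion on $S_3$ gives
$$6a=\epsilon_2-1\pm i\sqrt3\,\nu.$$
Suppose $\epsilon_2=0$. Then $a^3\in\mathbb R$ forces $\nu\in\{0,\pm1\}$, so $\tau=\frac12$. Equation (9) becomes $(N-1)(N^2-4)=12\epsilon_3$, which has no integer solution $N\ge3$.

Hence $\epsilon_2=1$, and (9) gives $\tau=\frac12$ and $\epsilon_3=0$. So $P'=(1-w)/2$. The operator $w$ commutes with $f_3$, and it is the identity on $[1]$, which is the range of $f_3E_{13}$. Therefore $P=f_3(1-w)/2$, and $f_3w\in\mathcal P_3$. Also $(1-f_3)w\in TL_3$, because $E_1w=E_1E_2$ and $E_2w=E_2E_1$. Thus $w\in\mathcal P_3$.

The flip of $M_N\otimes M_N$ is a product of two half-crossings, so $H$ is a classical subgroup of $PU_N$. Since $\mathcal P_2=TL_2$, it acts irreducibly on $\mathfrak{sl}_N$. Its Lie algebra is nonzero, so $H=PU_N$. This proves Theorem B.

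If $O_N\subset G\subset O_N^+$, then $-1\in G$, so odd tensor powers have no fixed vectors. By Tannaka–Krein duality [W], $G$ is determined by $PG$. Theorem B leaves at most three possibilities, and $O_N$, $O_N^*$, $O_N^+$ are distinct. This proves Theorem A. ∎

## 5. Proof of Theorem C

Let $U_N\subset G\subset U_N^+$, with fundamental representation $u$. Since $G$ contains the scalars, only balanced words in $u,\bar u$ have fixed vectors. Throughout this section, pairings join opposite colours once rotated to one line. Let $\mathcal D$ be the category of all pairings $p$ for which $T_p$ is a $G$-intertwiner. We must show that these $T_p$ span all $G$-intertwiners.

### 5.1. The easy envelope

By [MW1, MW2], $\mathcal D$ is $\mathcal I_D$ for a possibly empty subsemigroup $D\subset\mathbb N_0$, or $\mathcal S_m$ for some $m\ge1$. We restate their definitions using a set $\Lambda$ of *levels* and a symmetric relation $\sim$.

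- For $\mathcal I_D$, let $\Lambda=\mathbb Z$, and let $l\sim l'$ mean $|l-l'|\notin D$.
- For $\mathcal S_m$, let $\Lambda=\mathbb Z/m$, and let $l\sim l'$ always.

Read a balanced word as a walk on $\mathbb Z$ from $0$ to $0$. Relabel a step $u:l\to l+1$ as $v_l$, and a step $\bar u:l+1\to l$ as $\bar v_l$, with $l$ read in $\Lambda$. Call the resulting words *standard*. Differences of levels are the colour distances of [MW3].

Call a pairing of a word in the letters $v_l,\bar v_l$ *admissible* if each block stays on one level, and blocks of levels $l,l'$ cross only when $l\sim l'$. Then $\mathcal D$ consists exactly of the admissible pairings of standard words and their rotations.

Let $K=U_N$ if $0\sim0$, and $K=U_N^+$ otherwise. Let $\mathbb K$ be the graph product of copies of $K$, in the sense of [CF]. Its Hopf $*$-algebra is generated by the entries of biunitary $N\times N$ matrices $v_l$, where the entries of $v_l$ and $v_{l'}$ $*$-commute whenever $l\sim l'$. Admissible pairings form the category generated by cups, caps and admissible simple crossings. By Tannaka–Krein duality they span the $\mathbb K$-intertwiners between words.

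In particular, $v_l\mapsto u$ defines a Hopf $*$-homomorphism from the span of the coefficients of standard words to $\mathcal O(G)$. Let $I$ be its kernel. It suffices to prove the following statement.

> $(*)$ Every nontrivial irreducible $\mathbb K$-subrepresentation of a standard word is $G$-irreducible and has dimension greater than one.

### 5.2. Intertwiners between subwords

Subwords of standard words need not be standard, so we introduce some bookkeeping. Let $\mathcal W$ be the set of words obtained from standard words by two moves:

- exchange adjacent letters of distinct levels $l\sim l'$;
- delete an adjacent pair $e\bar e$, where $e$ is any letter.

The set $\mathcal W$ is closed under concatenation and conjugation. If $\Lambda=\mathbb Z$, the letters $v_l$ and $\bar v_l$ of each level alternate in every word of $\mathcal W$.

A *base* is a word $\omega$ with $\omega\bar\omega\in\mathcal W$. Every prefix of a word in $\mathcal W$ is a base. A *path* from a base $\omega$ to a base $\omega'$ is a word $s$ with $\omega s\overline{\omega'}\in\mathcal W$. Paths can be composed and reversed. An *arrow* is a $\mathbb K$-subrepresentation of a path. We write tensor products by juxtaposition.

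For a linear combination $a$ of coefficients of paths from $\omega$ to $\omega'$, write $a\equiv0$ if
$$\omega_{ij}\,a\,(\omega'_{kl})^*\in I\quad\text{for all }i,j,k,l.$$
By unitarity of the bases, such congruences can be multiplied on either side by coefficients of composable paths. They are also stable under $*$.

For arrows with the same source and target, let $\mathrm{Hom}(\alpha,\alpha')$ be the space of linear maps $x$ with $x\alpha\equiv\alpha'x$ entrywise. These spaces are closed under composition, tensor products and adjoints, and they contain all $\mathbb K$-intertwiners. So Schur's lemma and Frobenius reciprocity hold. Evaluating at $v_l=g\in U_N$ shows that every morphism is $U_N$-equivariant.

Call an arrow *simple* if its only endomorphisms are scalars. For loops at the empty base, this means $G$-irreducible.

**Lemma 5.1.** *A pairing that defines a morphism between paths is admissible.*

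*Proof.* By rotation, assume $T_p\in\mathrm{Hom}(1,s)$ for a loop $s$ at $\omega$. Nest $p$ inside cups joining $\omega$ to $\bar\omega$. This gives a $G$-fixed pairing of $\omega s\bar\omega\in\mathcal W$. Undoing the moves, by inserting cups and admissible crossings, gives a $G$-fixed pairing of a standard word. That pairing lies in $\mathcal D$, so it is admissible. Redoing the moves shows that $p$ is admissible. ∎

**Lemma 5.2.** *If $e$ is a letter and $M=e\bar e$ is a loop, then all morphisms between powers of $M$ are $\mathbb K$-intertwiners.*

*Proof.* By Tannaka–Krein duality, these morphisms define a quantum group between $PU_N$ and $PU_N^+$. By Theorem B it is one of the two; for $N=2$ they coincide. Its intertwiners are therefore spanned by pairings, and Lemma 5.1 applies. ∎

The constituents of the powers of $M$ are thus the irreducibles of $PK$, and they are simple. Write $M=1\oplus r$. The fusion rules of $PU_N$ and $PU_N^+$ show that nontrivial irreducibles have dimension greater than one. They also show that $r$ is the only irreducible restricting to the adjoint representation of $U_N$.

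A *syllable* is an irreducible $\mathbb K$-subrepresentation $a$, with $\dim a>1$, of a path whose letters all have the same level. This path alternates when $K=U_N^+$. If $e$ is its first letter, then $M=e\bar e$ is a loop at its source. The representation $a\bar a$ is a sum of constituents of powers of $M$, and it contains $1\oplus r$. The same holds for $\bar aa$ at the target.

Call a sequence of levels *reduced* if any two occurrences of a level $l$ are separated by some $l'\ne l$ with $l'\not\sim l$.

### 5.3. Reduced products are simple

**Proposition 5.3.** *A composable product $a_1\cdots a_k$ of syllables whose levels $l_1,\dots,l_k$ form a reduced sequence is simple.*

*Proof.* The case $k=1$ follows from Lemma 5.2. Let $k\ge2$ and put $b=a_2\cdots a_{k-1}$, with $b=1$ if $k=2$. Let $M=1\oplus r$ be the loop of level $l_1$ at the target of $a_1$, and $M'=1\oplus r'$ the loop of level $l_k$ at the source of $a_k$. Let $c$ and $c'$ denote irreducible constituents of powers of $M$ and $M'$ respectively. By induction, all the arrows $cb$ and $bc'$ are simple.

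Suppose $a_1ba_k$ is not simple. We have
$$\mathrm{End}(a_1ba_k)\cong\mathrm{Hom}(\bar a_1a_1b,\ ba_k\bar a_k).$$
So $cb\cong bc'$ for some $c,c'$ that are not both trivial. By dimension, both are nontrivial. Frobenius reciprocity gives $\bar cb\cong b\overline{c'}$, and hence $c\bar cb\cong bc'\overline{c'}$. Since $r\subset c\bar c$, after changing $c'$ we obtain a unitary morphism
$$x:rb\to bc'.$$

*We claim that $x$ is a multiple of the flip.* Regard $x$ as a vector in $b\otimes c'\otimes\bar b\otimes\bar r$. Each cyclically adjacent pair of factors is a simple arrow. The reduced density matrix of $x$ on such a pair is an endomorphism, so it is scalar.

A traceless Hermitian $X\in M_N(\mathbb C)$ acts, through the representations of $SU_N$, by traceless Hermitian operators $Y_1,\dots,Y_4$ on the four factors. By the previous paragraph, $\langle Y_ix,Y_{i+1}x\rangle=0$ for all $i$ modulo 4. By invariance, $\sum Y_ix=0$. Therefore
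$$\|(Y_2+Y_4)x\|^2=-\langle(Y_2+Y_4)x,(Y_1+Y_3)x\rangle=0.$$
So $x$ is invariant under $SU_N$ acting on $c'\otimes\bar r$ alone. Since $\dim c'=\dim r$, we may take $c'=r'$, and Schur's lemma gives
$$x(\xi\otimes\lambda)=T\lambda\otimes\iota\xi.$$
Here $T$ is a unitary operator on the space of $b$, and $\iota:M\to M'$ is the pairing with two through strings.

Iterating $x$ gives morphisms $r^jb\to b(r')^j$. For $j=2,3$, the representation $r^j$ has a nonzero fixed vector $\xi$, given by the trace of a product of $j$ matrices. So $\lambda\mapsto T^j\lambda\otimes\iota^{\otimes j}\xi$ is a morphism $b\to b(r')^j$. For nontrivial $c'$, the arrow $bc'$ is simple and of larger dimension than $b$. Every morphism $b\to b(r')^j$ therefore has the form $\lambda\mapsto\lambda\otimes\xi'$. Thus $T^2$ and $T^3$ are scalar, and so is $T$. This proves the claim.

Identify the spaces of $M$ and $M'$ by $\iota$. Use a basis of Hermitian matrices, so that their coefficients are self-adjoint. We have shown that
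$$M_{ij}\,b_{pq}\equiv b_{pq}\,M'_{ij}.\tag{10}$$

Suppose $k\ge3$. By (10) and its adjoint, the coefficients of $M$ commute, up to congruence, with those of $b\bar b$. Now $b\bar b$ contains $a_2\bar a_2$, which contains a copy of a loop $e\bar e$ of level $l_2$. So the pairing that exchanges $M$ and $e\bar e$ is a morphism. Lemma 5.1 gives $l_1\sim l_2$, and reducedness gives $l_1\ne l_2$.

Thus $M$ commutes with $a_2$ in $\mathbb K$, and $M$ is also a loop at the target of $a_2$. Using unitarity to cancel $a_2$, we get (10) with $a_3\cdots a_{k-1}$ in place of $b$. Repeating the argument gives $l_1\sim l_i$ and $l_1\ne l_i$ for all $1<i<k$.

For every $k\ge2$ we end with $M_{ij}\equiv M'_{ij}$. So $\iota$ is a morphism, and Lemma 5.1 gives $l_1=l_k$. This contradicts reducedness. ∎

*Proof of $(*)$.* Let $\pi$ be a nontrivial irreducible $\mathbb K$-subrepresentation of a standard word. Among the words of $\mathcal W$ containing $\pi$, choose one of minimal length. Subject to this, minimise the number of its maximal one-level segments $s_1,\dots,s_k$. Their levels form a reduced sequence, since otherwise two segments could be merged.

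Choose irreducibles $a_i\subset s_i$ with $\pi\subset a_1\cdots a_k$. If $\Lambda=\mathbb Z$, each $s_i$ alternates. If $\Lambda=\mathbb Z/m$, each level occurs in at most one segment, so each $s_i$ is balanced. In either case, $\dim a_i=1$ would force $a_i$ to be trivial and $s_i$ to be balanced. We could then delete $s_i$, contradicting minimality.

So the $a_i$ are syllables, composable along the prefixes of the word. By Proposition 5.3, $a_1\cdots a_k$ is a simple loop at the empty base. Hence it equals $\pi$, is $G$-irreducible, and has dimension greater than one.

The $G$-fixed vectors in every standard word are therefore $\mathbb K$-fixed, so they are spanned by $\mathcal D$. This proves Theorem C. ∎
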